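# A Nearly Linear Algorithm for the Linear Arrow-Debreu Market

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that equilibria of exchange markets with linear utilities can be computed to high accuracy at nearly linear cost. For a market with $m$ nonzero utilities and endowments, our randomized algorithm finds an $\epsilon$-equilibrium with an expected number of $m\log^{O(1)}m\cdot\log(1/\epsilon)$ arithmetic operations. The bound does not depend on the values of the utilities or endowments. For an irreducible market with $n$ agents and goods and integer data bounded by $U$, we obtain an exact equilibrium with $\tilde O(mn\log(nU))$ operations. The algorithm adjusts prices and money flows together. We write each adjustment as a sparse monotone system on a tree of cuts, and we solve such a system at a cost nearly linear in the $\ell_1$-norm of its solution.

## 1 Introduction

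In the exchange market of Walras, agents sell what they own and use the proceeds to buy what they like. We show that, for linear utilities, each bit of accuracy in an equilibrium costs only a polylogarithmic factor more than reading the input.

The market has a set $B$ of agents and a set $C$ of divisible goods. Agent $i$ owns the share $w_{ij}\ge0$ of good $j$, where $\sum_iw_{ij}=1$, and has utility $u_{ij}\ge 0$ for the whole of it. Every agent likes at least one good. Let $n=|B|+|C|$, and let $m\ge n$ be the number of nonzero $u_{ij}$ and $w_{ij}$. At prices $p$, agent $i$ has income $I_i=\sum_jw_{ij}p_j$. Positive prices $p$ and an allocation $x\ge0$ form an *$\epsilon$-equilibrium* if

- every good is sold: $\sum_ix_{ij}=1$;
- every income is spent: $\sum_jp_jx_{ij}=I_i$;
- every agent is nearly optimal: $\sum_ju_{ij}x_{ij}\ge(1-\epsilon)\,I_i\max_ju_{ij}/p_j$.

An *equilibrium* is a $0$-equilibrium. Arrow and Debreu [2] proved existence for a large class of markets, and Gale [16] characterized existence in the linear case.

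The first finite algorithm is due to Eaves [15]. Jain [20] obtained polynomial time with the ellipsoid method, and Ye [31] gave an interior point method that uses $O(n^4\log(1/\epsilon))$ operations. The first combinatorial polynomial algorithm, by Duan and Mehlhorn [13], takes time $O(n^{10}\log^2(nU))$ for integer utilities at most $U$. Duan, Garg and Mehlhorn [12] reduced this to $O(n^7\log^3(nU))$, and Garg and Végh [18] gave a strongly polynomial algorithm with $O(n^{10}\log^2n)$ operations. The cutting plane method of Jiang, Lee, Song and Wong [21] gives $O(mn^2\log(nU))$, the best published weakly polynomial bound known to us. These bounds are for markets in which each agent owns one good. Chaudhury and Mehlhorn [6] treat general endowments.

There are also approximation schemes whose cost is polynomial in $1/\epsilon$, such as the auction of Garg and Kapoor [17] and the $O(\frac n\epsilon(m+n\log n))$ algorithm of Ghiyasvand and Orlin [19]. The notion of approximation varies somewhat among these papers.

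We prove the following. Throughout, $\tilde O$ hides factors $\log^{O(1)}m$ and nothing else.

**Theorem 1.** *For every linear exchange market and every $0<\epsilon\le1/2$, an $\epsilon$-equilibrium can be computed with an expected number of $\tilde O(m\log(1/\epsilon))$ operations.*

A market is *irreducible* if the digraph with arcs $i\to j$ for $u_{ij}>0$ and $j\to i$ for $w_{ij}>0$ is strongly connected.

**Theorem 2.** *Suppose that the market is irreducible, that the utilities are integers at most $U$, and that the shares of each good have a common denominator at most $U$. Then an exact equilibrium can be computed with an expected number of $\tilde O(mn\log(nU))$ operations.*

The output is always correct, and only the cost is random. We count arithmetic operations, as specified in Section 1.2. Section 2 gives the algorithm in terms of one subroutine, and Section 3 implements that subroutine.

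### 1.1 Further Related Work

The exchange market contains two problems that have been studied with different tools.

If every agent likes a single good, the equilibrium prices form the stationary distribution of a Markov chain. The fast algorithms for this problem are the directed Laplacian solvers of Cohen et al. [8, 9].

If incomes are fixed, we obtain Fisher's market. It is a flow problem with separable convex costs [29], so the $m^{1+o(1)}$ methods of Chen et al. [7] apply; see also [22]. No such formulation is known for exchange markets, and the convex program of Devanur, Garg and Végh [10] is not separable.

Theorem 1 also covers the bipartite perfect matching problem. Take $0/1$ utilities and one good per agent. If a perfect matching exists, the utilities in an $\epsilon$-equilibrium have product at least $(1-\epsilon)^{|B|}$ and sum at most $|B|$. For inverse polynomial $\epsilon$, the allocation is then an almost perfect fractional matching. Calling the algorithm of [7] would therefore be too slow for us, and the proof of Theorem 1 uses no exact flow algorithm. Its only substantial black box is the tree of cuts of Räcke, Shah and Täubig [26] and Peng [25].

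Several of our ingredients have earlier sources.

- Multiplying money flows along with prices is the idea of [13]. The monotonicity that it produces is the property of Eulerian Laplacians used in [9].
- Comparing two price vectors through the level sets of their ratios is standard; see [10, 18].
- Our centered states form a wide neighborhood of a central path, as in [23].
- Preconditioning by cuts is due to Sherman [28]. Treating capacities one range at a time is a standard device; see [24].
- The solver of Section 3.1 is a version of the stochastic primal-dual hybrid gradient method of Chambolle, Ehrhardt, Richtárik and Schönlieb [5]. Other adaptive step sizes and sampling rules appear in [3, 4, 14, 30]. Our doubling rule is designed to make the cost depend on an $\ell_1$-norm.

### 1.2 Model and Definitions

An *operation* is an addition, subtraction, multiplication, division, comparison or square root of real numbers, or the drawing of a uniform random number. We fix $\delta=10^{-4}$ and $\lambda=1+\delta$.

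We work in a network on $V=B\cup C\cup\{0\}$, where $0$ is called the *bank*. Every vertex has a price $p_v>0$, and $p_0=1$. The price of an agent stands for what it pays per unit of utility. An arc $e=(a,b)$ is of one of two kinds.

- A *fixed* arc has a weight $w_e\ge0$ and carries the flow $f_e=w_ep_a$.
- A *free* arc has a gain $\gamma_e>0$ and may carry any positive flow. Its *slack* is $s_e=1-\gamma_ep_a/p_b$.

The *market arcs* are a fixed arc $(j,i)$ of weight $w_{ij}$ for each $w_{ij}>0$, and a free arc $(i,j)$ of gain $\gamma_{ij}=u_{ij}/(2\max_ku_{ik})$ for each $u_{ij}>0$.

Each $v\ne0$ also has four *bank arcs*. Two are fixed arcs $(0,v)$ and $(v,0)$. The others are a free *floor arc* $(0,v)$ of gain $\ell_v$ and a free *ceiling arc* $(v,0)$ of gain $1/h_v$. These two have positive slack exactly when $\ell_v<p_v<h_v$. The algorithm changes the bank arcs from time to time, but it always keeps $h_v\le\lambda^8\ell_v$.

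Let $M=O(m)$ be an upper bound on the number of arcs, chosen larger than a suitable absolute constant. For $\xi\in\mathbb R^V$ and $e=(a,b)$, write $\nabla\xi_e=\xi_a-\xi_b$. A real vector $g$ on the arcs is a *circulation* if it is conserved at every vertex. Equivalently, $\sum_eg_e\nabla\xi_e=0$ for all $\xi$.

### 1.3 Overview of the algorithm

The bank pays one unit of money to every vertex and puts a cap on every price. It takes the money back at vertices that reach their caps, so only these can have excess demand, and the total excess is $O(n)$. In each round we raise the caps by a constant factor. After $O(\log(n/\epsilon))$ rounds, the excess is negligible compared with the capped prices.

A round consists of $O(\log m)$ *adjustments*. Each changes the products $f_es_e$, which measure the money spent on suboptimal goods, by a constant factor on average. We let the flow out of a vertex grow with its price. The resulting linearized problem is not the minimization of a convex potential, but it is monotone.

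To solve it, we write the price changes as a combination of cuts that form a tree. In these coordinates the problem is sparse, and it has a solution of $\ell_1$-norm $\tilde O(m)$. A few variables may be very large, and we do not know in advance which ones. Our solver visits a variable more often as it grows, so that the total work is bounded by the $\ell_1$-norm.

## 2 The Algorithm

### 2.1 Centered states

A *state* $(p,f,z)$ consists of prices, a flow $f$ with $f_e=w_ep_a$ on the fixed arcs, and an *error flow* $z$ that vanishes on the free arcs, such that $f+z$ is a circulation. For a parameter $\mu>0$, define the *capacities*

$$c_e=f_e/\mu\quad(e\text{ free}),\qquad c_e=1+\sqrt{f_e/\mu}\quad(e\text{ fixed}).$$

**Definition 1.** A state is *$\mu$-centered* if

- (C1) $f_e>0$ and $f_es_e\ge\mu$ on every free arc;
- (C2) $\sum_{e\text{ free}}f_es_e\le10M\mu$;
- (C3) $|z_e|\le\mu c_e$ on every fixed arc.

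It is *well centered* if (C2) and (C3) hold with their right-hand sides halved.

In a centered state, $c_e\ge1/s_e\ge1$ on the free arcs. For $v\neq0$, let $r_v$ be the net outflow of $f+z$ at $v$ over the market arcs. The $r_v$ sum to zero. We write $r(S)=\sum_{v\in S}r_v$.

The first lemma says that a set whose prices rise faster than the rest must increase its net outflow at least in proportion.

**Lemma 1.** *Let $(p,f,z)$ and $(p',f',z')$ satisfy (C1)–(C3) on the market arcs, with parameters at most $\mu$. Suppose that $\theta$ and the ratios $\rho_v=p'_v/p_v$ lie in $[1/2,2]$, and that $|\rho_v-\theta|\ge\omega$ for all $v\ne0$, where $0<\omega\le1$. Then $S=\{v\ne0:\rho_v>\theta\}$ satisfies*

$$r'(S)\ge\theta\,r(S)-37M\mu/\omega .$$

*Proof.* We bound the contribution to $r'(S)-\theta r(S)$ of each market arc $e=(a,b)$ with exactly one end in $S$.

A fixed arc contributes at least

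$$|\rho_a-\theta|f_e-|z'_e|-\theta|z_e|\ \ge\ \omega f_e-3\mu-4\sqrt{\mu f_e}\ \ge\ -7\mu/\omega .$$

For a free arc leaving $S$, we have $1-s_e=(1-s'_e)\rho_b/\rho_a\le1-\omega$. It contributes at least $-\theta f_e\ge-2f_es_e/\omega$. In the same way, a free arc entering $S$ has $s'_e\ge\omega$ and contributes at least $-f'_es'_e/\omega$. Now sum over the arcs and use (C2). ∎

### 2.2 Price and Flow Adjustment

Fix a $\mu$-centered state and a target $\mu'\in[\mu/2,2\mu]$. We want to multiply each price $p_v$ by about $1+\xi_v$. The accompanying change of flow is

$$J(\xi)_e=f_e\xi_a+z_e\frac{\xi_a+\xi_b}2=(f_e+z_e)\frac{\xi_a+\xi_b}2+\frac{f_e}2\nabla\xi_e .$$

Since $f+z$ is a circulation, $\sum_e(f_e+z_e)(\xi_a^2-\xi_b^2)=0$. Therefore

$$\sum_eJ(\xi)_e\nabla\xi_e=\frac12\sum_ef_e(\nabla\xi_e)^2.\tag{1}$$

**Definition 2.** A *direction* is a pair $(\xi,g)$ such that $\xi_0=0$, the vector $g+J(\xi)$ is a circulation, and the following hold with $\sigma_e=s_e-\nabla\xi_e$.

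- (D1) On every fixed arc, $|g_e-f_e|\le\delta\mu c_e$.
- (D2) There are positive numbers $\bar g_e,\bar\sigma_e$ for the free arcs such that

$$|g_e-\bar g_e|\le\delta f_e,\qquad|\sigma_e-\bar\sigma_e|\le\delta s_e,\qquad\bar g_e\bar\sigma_e\ge2\mu',\qquad\sum_e\bar g_e\bar\sigma_e\le3M\mu'.$$

A direction is *exact* if $g_e=f_e$ on the fixed arcs, and $g_e,\sigma_e>0$ and $g_e\sigma_e=2\mu'$ on the free arcs.

**Lemma 2.** *An exact direction exists. Every direction satisfies $|\xi_v|\le9\delta$ for all $v$, and*

$$\sum_{e\text{ free}}(g_es_e+f_e\sigma_e)+\frac14\sum_ef_e(\nabla\xi_e)^2\le\sum_{e\text{ free}}g_e\sigma_e+16M\mu.\tag{2}$$

*Proof.* The polytope $\mathcal X=\{\xi:\xi_0=0,\ \nabla\xi_e\le s_e\text{ for all free }e\}$ is bounded because of the bank arcs, and $0$ lies in its relative interior. Map $\xi\in\mathcal X$ to the minimizer $\zeta\in\mathcal X$ of

$$-2\mu'\sum_{e\text{ free}}\log(s_e-\nabla\zeta_e)+\sum_{e\text{ fixed}}f_e\nabla\zeta_e+\sum_eJ(\xi)_e\nabla\zeta_e .$$

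This function is strictly convex and infinite on the boundary, so the map is well defined and continuous. By Brouwer's theorem it has a fixed point. The optimality conditions at that point give an exact direction.

Now take any direction. Floor and ceiling arcs have slack at most $1-\lambda^{-8}\le8\delta$, and (D2) gives $\nabla\xi_e\le(1+\delta)s_e$. Hence $|\xi_v|\le9\delta$.

Both $g+J(\xi)$ and $f+z$ are circulations, so (1) gives

$$\sum_e(g_e-f_e-z_e)\nabla\xi_e+\frac12\sum_ef_e(\nabla\xi_e)^2=0 .$$

In the first sum, a free arc contributes $g_es_e+f_e\sigma_e-g_e\sigma_e-f_es_e$. A fixed arc contributes at most $2\mu c_e|\nabla\xi_e|\le6\mu+f_e(\nabla\xi_e)^2/4$ in absolute value. Together with (C2), this proves (2). ∎

Given a direction, put $\xi'_v=\xi_v+10\delta\in[\delta,19\delta]$, and define

$$p'_v=\frac{1+\xi'_v}{1+10\delta}\,p_v,\qquad f'+z'=\frac{g+J(\xi')}{1+10\delta}.\tag{3}$$

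The sum $f'+z'$ is split according to $f'_e=w_ep'_a$ on fixed arcs and $z'_e=0$ on free arcs.

**Lemma 3.** *The triple $(p',f',z')$ is a well centered state with parameter $\mu'$.*

*Proof.* We have $p'_0=1$. Since $J(\xi')=J(\xi)+10\delta(f+z)$, the vector $f'+z'$ is a circulation.

On a free arc,

$$f'_e=\frac{g_e+\xi'_af_e}{1+10\delta},\qquad s'_e=\frac{\sigma_e+\xi'_as_e}{1+\xi'_b}.$$

The numerators lie in $[\bar g_e,\bar g_e+20\delta f_e]$ and $[\bar\sigma_e,\bar\sigma_e+20\delta s_e]$. This gives (C1).

Let $H=\sum(\bar g_es_e+f_e\bar\sigma_e)$ and $\Sigma=\sum f_es_e\le20M\mu'$, both summed over the free arcs. By (2) and (D2),

$$H-2\delta\Sigma\le3M\mu'+\delta H+\delta^2\Sigma+32M\mu',$$

so $H\le36M\mu'$. Hence $\sum f'_es'_e\le3M\mu'+20\delta H+400\delta^2\Sigma\le5M\mu'$.

On a fixed arc, $(1+10\delta)z'_e=g_e-f_e+z_e(\xi'_a+\xi'_b)/2$, so $|z'_e|\le20\delta\mu c_e$. Since $\mu\le2\mu'$ and $f_e\le2f'_e$, we have $\mu c_e\le2\mu'c'_e$. Thus $|z'_e|\le\mu'c'_e/2$. ∎

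**Lemma 4.** *With $\tilde O(m)$ operations one can compute a pair $(\xi,g)$ that is a direction with probability at least $1/3$.*

The proof occupies Section 3.

An *adjustment* applies Lemma 4 and then (3), and tests whether the result is a well centered state. If it is not, the result is discarded and the attempt is repeated. The expected cost is $\tilde O(m)$. To *move to* a parameter means to reach it by adjustments, doubling or halving $\mu$ each time except possibly the last.

### 2.3 Whole procedure

The caps in round $k$ are $P_k(j)=\lambda^k$ for goods and $P_k(i)=\lambda^{2k}$ for agents. The algorithm is shown in Figure 1.

> Set $\mu_0=\delta^3/M^2$ and $\mu_1=16n$. Let $R$ be minimal with $\lambda^{R-1}\ge4n/\epsilon$.
>
> Set all prices to $1$, set $z=0$, and set $f_e=\mu_0/s_e$ on the free market arcs.
>
> **For** $k=1,\dots,R$:
>
> (a) For each $v\ne0$, set $\ell_v=\lambda^{-3}p_v$ and $h_v=\min(\lambda^5p_v,P_k(v))$. Put the flow $\mu_0/(1-1/\lambda)$ on its floor arc and on its ceiling arc. Choose the weights of the fixed arcs $(0,v)$ and $(v,0)$ so that they carry $\max(r_v,0)$ and $\max(-r_v,0)$, with no error flow.
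>
> (b) Move to $\mu_1$.
>
> (c) Give each fixed arc $(0,v)$ weight $1$ and each fixed arc $(v,0)$ weight $0$. Change $z$ so that $f+z$ stays the same.
>
> (d) Move to $\mu_0$, or to $\mu_0/\lambda^R$ if $k=R$.
>
> Return the prices of the goods and the allocation of Lemma 6.

*Figure 1: The whole algorithm.*

**Lemma 5.** *Steps (b) and (d) start from centered states. After round $k\ge0$, every $v\ne0$ satisfies*

1. *$p_v\le P_k(v)$;*
2. *$r_v\le1+\delta/10$;*
3. *$r_v\ge1-\delta/10$ if $p_v\le P_k(v)/\lambda$.*

*Proof.* For $k=0$, all prices equal their caps and all $r_v$ are at most $1$. Assume the three claims after round $k-1$. Since the $r_v$ sum to zero, $|r_v|\le2n$.

Before step (a), the market arcs satisfy the inequalities of a well centered state with parameter $\mu_0$. The new floor and ceiling arcs have slack between $1-1/\lambda$ and $5(1-1/\lambda)$, so their products $f_es_e$ lie in $[\mu_0,5\mu_0]$. Thus step (a) produces a $\mu_0$-centered state.

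After step (b), each fixed bank arc carries at most $4n=\mu_1/4$, and so its error is at most $3\mu_1/4$. Step (c) changes this error by at most $\mu_1/4$. The state therefore remains $\mu_1$-centered.

Let unprimed quantities refer to the end of round $k-1$, and primed ones to the end of round $k$. Claim 1 follows from $p'_v<h_v$.

By conservation, $r'_v$ equals $1$, plus the floor flow, minus the ceiling flow, up to an error of $2\mu_0+\sqrt{\mu_0}$. By (C2), a free arc with slack at least $1-1/\lambda$ carries at most $20M\mu_0/\delta$. Hence

$$r'_v\le1+\delta/10\ \text{ if }p'_v\ge\lambda\ell_v,\qquad r'_v\ge1-\delta/10\ \text{ if }p'_v\le h_v/\lambda.\tag{4}$$

Claims 2 and 3 follow from (4) once we show that every ratio $\rho_v=p'_v/p_v$ lies in $[\lambda^{-2},\lambda^4]$.

Put $\omega=\delta/(8n)$. Every interval of length at least $\delta/2$ contains a point $\theta$ at distance at least $\omega$ from all $n$ ratios. For this $\omega$, the error term of Lemma 1 is at most $\delta/10$.

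Suppose some ratio exceeds $\lambda^4$. Choose such a $\theta$ in $[\lambda^3,\lambda^4]$, and let $S=\{v\ne0:\rho_v>\theta\}$, which is nonempty. Every $v\in S$ has $p_v<P_k(v)/\lambda^3\le P_{k-1}(v)/\lambda$, so $r_v\ge1-\delta/10$. Lemma 1 and (4) give

$$(1+\delta/10)|S|\ \ge\ r'(S)\ \ge\ \lambda(1-\delta/10)|S|-\delta/10,$$

which is false.

Suppose some ratio is below $\lambda^{-2}$. Choose $\theta$ in $[\lambda^{-2},\lambda^{-1}]$, and let $T=\{v\neq0:\rho_v<\theta\}$, which is nonempty. Both $r$ and $r'$ sum to zero, so Lemma 1 gives $r'(T)\le\theta r(T)+\delta/10$. With (4), we obtain

$$(1-\delta/10)|T|\ \le\ (1+\delta/10)|T|/\lambda+\delta/10,$$

which is also false. ∎

**Lemma 6.** *The final state yields an $\epsilon$-equilibrium with $O(m)$ operations.*

*Proof.* The final parameter is $\mu_0/\lambda^R$, and a fixed market arc carries at most $\lambda^R$. So the errors $|z_e|$ on the market arcs sum to at most $1/10$, and $\sum f_es_e\le\epsilon/4$.

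Every agent $i$ has an arc of gain $1/2$, so $p_i<2\lambda^R\le P_R(i)/\lambda$. By Lemma 5, its spending $F_i=\sum_jf_{ij}$ is at least $I_i+1/2$.

A good with $p_j\le\lambda^{R-1}$ receives $\sum_if_{ij}\le p_j$. Any other good receives at most $p_j+2n\le(1+\epsilon/2)p_j$. Define

$$x_{ij}=\Bigl(1-\frac\epsilon2\Bigr)\frac{I_i}{F_i}\cdot\frac{f_{ij}}{p_j}.$$

No good is oversold and no agent overspends. Since $\gamma_{ij}/p_j=(1-s_{ij})/p_i\le1/p_i$,

$$\sum_j\gamma_{ij}x_{ij}\ \ge\ \Bigl(1-\frac\epsilon2\Bigr)\frac{I_i}{F_i}\cdot\frac{F_i-\epsilon/4}{p_i}\ \ge\ (1-\epsilon)I_i\max_j\frac{\gamma_{ij}}{p_j}.$$

The gains of an agent are proportional to its utilities, so the agent is nearly optimal.

Finally, the unsold goods are worth exactly the unspent money. Assign them greedily to the agents who have money left. This takes $O(n)$ steps and lowers no utility. ∎

### 2.4 Extraction of the Equilibrium Prices

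**Lemma 7.** *Under the assumptions of Theorem 2, there is an $\epsilon=(nU)^{-O(n)}$ for which any $\epsilon$-equilibrium can be turned into an equilibrium with $O(mn\log(nU))$ operations.*

*Proof.* Scale the prices so that the smallest is $1$. We first bound the largest, by a gap argument like that of [13].

Let $P'<P$ be consecutive price levels. By irreducibility, some agent $i$ owns part of a good of price at least $P$ and likes a good of price at most $P'$. If $P>2UP'$, the goods of price at least $P$ give $i$ less than half of its best utility per unit of money. For $\epsilon\le1/4$, it then spends at least $I_i/2\ge P/(2U)$ on the other goods, which are worth at most $nP'$. So $P\le2nUP'$ in either case, and all prices are at most $(2nU)^n$.

Put $f_{ij}=p_jx_{ij}$, $\beta_i=\min_jp_j/u_{ij}$, and $\epsilon_1=\sqrt{\epsilon n}\,(2nU)^n$. Near optimality gives $f_{ij}(p_j-u_{ij}\beta_i)\le\epsilon I_ip_j\le\epsilon_1^2$. Let $F$ be the set of pairs with $p_j-u_{ij}\beta_i\le\epsilon_1$. Every agent occurs in $F$, and $f_{ij}\le\epsilon_1$ outside $F$. Consider the following linear system in $(p,\beta,f)$:

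$$p\ge1,\qquad f\ge0,\qquad\sum_if_{ij}=p_j,\qquad\sum_jf_{ij}=\sum_jw_{ij}p_j,$$

$$u_{ij}\beta_i\le p_j\ \text{ with equality on }F,\qquad f_{ij}=0\ \text{ outside }F.$$

Its solutions are equilibria, and our point violates it by at most $\epsilon_1$.

Scale the column of each $p_j$ to make it integral. The columns of $f$ form a totally unimodular matrix, and the other $n$ columns have $\ell_1$-norm $O(nU)$. So all subdeterminants are at most $(nU)^{O(n)}$. By Cramer's rule, the least possible maximum violation is either $0$ or at least $(nU)^{-O(n)}$. For small enough $\epsilon$ the system is therefore feasible. By the sensitivity theorem for linear systems [27, Theorem 10.5], it has a solution $(p^*,\beta^*,f^*)$ within distance $(nU)^{O(n)}\epsilon_1$ of our point.

Call a connected component of the undirected graph formed by $F$ and the ownership arcs a *community*. We claim that the vectors $(p,\beta)$ of any two solutions are proportional on each community. Let $S$ be the set of its vertices where their ratio takes its largest value $\rho$. No pair of $F$ crosses $S$, so in both solutions the ownership flow out of $S$ equals the ownership flow into $S$. From one solution to the other, the outflow is multiplied by $\rho$. The inflow is multiplied by less than $\rho$, unless no ownership arc enters $S$. Hence no ownership arc crosses $S$, and $S$ is the whole community.

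The system has a vertex. Thus, within a community, $p^*_j/p^*_k$ is a fraction with numerator and denominator $(nU)^{O(n)}$. For small enough $\epsilon$, we recover it from $p_j/p_k$ by continued fractions. If the partial quotients are found by doubling and binary search, this takes $O(n\log(nU))$ operations per good.

We now know $p^*$ and $\beta^*$ up to one factor per community. The inequalities $u_{ij}\beta_i\le p_j$ bound the ratios of these factors, and they are satisfiable. The multiplicative Bellman–Ford algorithm finds positive factors satisfying them in $O(mn)$ operations. Rescaling $f^*$ on each community shows that the resulting prices admit an equilibrium flow on $F$. One maximum flow computation finds it in $O(mn\log n)$ operations [11]. ∎

When each agent owns one good, irreducibility can be replaced by the existence of an equilibrium. One solves the strongly connected components separately and rescales their prices in topological order, as in [13, 20].

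## 3 Nearly Linear Time

It remains to prove Lemma 4. We give a general solver in Section 3.1, construct the coordinates in Section 3.2, and combine the two in Section 3.3.

### 3.1 Sparse Monotone Systems

In this section $|\cdot|$ is the Euclidean norm. A set $\mathcal R$ of pairs of vectors is *monotone* if $\langle\phi-\phi',\psi-\psi'\rangle\ge0$ for all $(\phi,\psi),(\phi',\psi')\in\mathcal R$. A finite list of pairs has means $\bar\phi,\bar\psi$. Its *covariance* is the mean of $\langle\phi-\bar\phi,\psi-\bar\psi\rangle$. The covariance of a list from a monotone set is nonnegative.

A *system* has *coordinates* $j$, a vector $q$ with $|q_j|\le1$, and *blocks* $i$. Block $i$ has a monotone set $\mathcal R_i$ and a matrix $K_i$ whose columns are indexed by the coordinates. We seek $y$ and $\phi_i$ with

$$\sum_iK_i^T\phi_i=q,\qquad(\phi_i,K_iy)\in\mathcal R_i\ \text{ for all }i.$$

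We abbreviate the first sum as $K^T\phi$. Let $k_{ij}$ be the norm of column $j$ of $K_i$. We assume the following for given $\kappa\le N$, with $N$ larger than an absolute constant.

- (S1) Each $K_i$ has at most $\kappa$ rows and at most $\kappa$ nonzero columns. Moreover, $k_{ij}\le1$ and $\sum_ik_{ij}\le2$.
- (S2) Each $\mathcal R_i$ contains a pair with $|\phi|+|\psi|\le4$. For all $\tau>0$ and $\omega$, it contains a pair with $\phi+\tau\psi=\omega$, which can be computed with $\kappa^{O(1)}$ operations.
- (S3) There are $y^*$ and $(\phi^*_i,\psi^*_i)\in\mathcal R_i$ with $\|K^T\phi^*-q\|_\infty\le N^{-3}$ and $|K_iy^*-\psi_i^*|\le N^{-3}$. The number of blocks and coordinates, plus $\|y^*\|_1+\sum_i|\phi^*_i|$, is at most $N$.

**Theorem 3.** *Let $1/N\le\eta\le1$. With $N(\kappa\log N)^{O(1)}/\eta$ operations one can compute $\hat y$ and $\hat\phi_i$ such that the following hold with probability at least $1/2$.*

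1. *$\|K^T\hat\phi-q\|_\infty\le\eta$ and $\|\hat y\|_1+\sum_i|\hat\phi_i|=O(N\log N)$.*
2. *Each block has a list of pairs from $\mathcal R_i$ whose means satisfy $|\bar\phi_i-\hat\phi_i|\le\eta$ and $|\bar\psi_i-K_i\hat y|\le\eta$.*
3. *The covariances of these lists sum to at most $\eta N$.*

The lists are not computed. The solver is shown in Figure 2. Let $L=\log N$. We take $W$ to be a sufficiently large constant multiple of $NL$, and then $T$ to be a sufficiently large constant multiple of $\kappa L^2W/\eta$.

Each variable $y_j$ or $\phi_i$ has a *scale* $G_j$ or $G_i$. The *rate* of block $i$ is $\nu_i=G_i+\sum_jk_{ij}G_j$, and its *step* is $\tau_i=G_i/\nu_i\le1$. Its *proposal* is the pair $(\phi_i^+,\psi_i^+)\in\mathcal R_i$ with

$$\phi_i^++\tau_i\psi_i^+=\phi_i+\tau_iK_iy .$$

We write $\Delta_i=\phi_i^+-\phi_i$.

> Set all variables to $0$, all scales to $1$, and the counter of each block to $0$.
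>
> **Repeat** $T$ times:
>
> 1. For all $j$, add $G_j(q-K^T\phi)_j/W$ to $y_j$.
> 2. For all $j$, double $G_j$ while $|y_j|>G_j$.
> 3. Select block $i$ with probability $\nu_i/W$, and no block with the remaining probability. For the selected block, compute the proposal, set $\phi_i=\phi_i^+$, and subtract $G_j(K_i^T\Delta_i)_j/\nu_i$ from each $y_j$.
> 4. Add $|\Delta_i/G_i|^2$ to the counter of the selected block. While $|\phi_i|>G_i$ or the counter exceeds $1$, double $G_i$ and reset the counter to $0$.
> 5. If $\sum_iG_i+2\sum_jG_j>W/16$, stop and report failure.

*Figure 2: The solver.*

A superscript $t$ denotes the value at the start of line 3 in iteration $t$, and $\chi_i^t$ indicates that block $i$ is selected. The output is

$$\hat y=\frac1T\sum_ty^t,\qquad\hat\phi_i=\frac1T\sum_t\Bigl(\phi_i^t+\chi_i^t\frac W{\nu_i^t}\Delta_i^t\Bigr).$$

The list of block $i$ consists of its $T$ proposals, whether selected or not.

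*Proof of Theorem 3.*

**Magnitudes.** At the start of line 3, $|y_j|\le G_j$ and $|\phi_i|\le G_i$. Hence $|K_iy|\le\nu_i$ and $|\phi_i+\tau_iK_iy|\le2G_i$. By monotonicity, $\phi$ is a nonexpansive function of $\phi+\tau\psi$ on $\mathcal R_i$. Comparison with the small pair in (S2) gives $|\phi_i^+|\le10G_i$ and $|\Delta_i|\le11G_i$.

So line 3 changes $y_j$ by at most $11G_j$. By the test in line 5, line 1 changes it by at most $G_j$. Therefore line 2 multiplies a scale by at most $16$, and the probabilities in line 3 sum to at most $1$. Every variable is always at most $13$ times its scale in norm. Every scale remains $O(W)$, and is thus doubled $O(\log W)$ times.

**The potential.** Let $\zeta$ range over all variables, with scale $G$ and starred value $\zeta^*$. Define

$$\Phi=\sum_\zeta\frac{|\zeta|^2/2-\langle\zeta,\zeta^*\rangle}G .$$

Initially $\Phi=0$, and always $\Phi\ge-13N$. Adding $d$ to $\zeta$ changes $\Phi$ by

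$$\frac{\langle d,\zeta+d-\zeta^*\rangle}G-\frac{|d|^2}{2G}=\frac{\langle d,\zeta-\zeta^*\rangle}G+\frac{|d|^2}{2G}.$$

Consider one iteration, and let $y,\phi$ be the values at the start of line 3. Line 1 has changed $\Phi$ by at most $\langle q-K^T\phi,y-y^*\rangle/W$. If block $i$ is selected, line 3 changes $\Phi$ by

$$\frac{\langle K_iy-\psi_i^+,\phi_i^+-\phi_i^*\rangle-\langle\Delta_i,K_i(y-y^*)\rangle}{\nu_i}-\frac{|\Delta_i|^2}{2G_i}+\frac{\sum_jG_j(K_i^T\Delta_i)_j^2}{2\nu_i^2}.$$

Since $\nu_i^2\ge4G_i\sum_jk_{ij}^2G_j$, the last two terms sum to at most $-|\Delta_i|^2/(4G_i)$. Take the expectation of the first term over the selection, and add the bound for line 1. The result is

$$\frac1W\Bigl(\langle q-K^T\phi^*,y-y^*\rangle+\sum_i\langle K_iy^*-\psi_i^+,\phi_i^+-\phi_i^*\rangle\Bigr)=-\frac DW+O(N^{-3}),$$

where $D=\sum_i\langle\psi_i^+-\psi_i^*,\phi_i^+-\phi_i^*\rangle\ge0$. Here we used (S3) and $\|y\|_1+\sum_i|\phi_i^+|=O(W)$.

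Doubling a scale $G$ changes $\Phi$ by at most $-|\zeta|^2/(4G)+O(|\zeta^*|)$. If the cause is $|\zeta|>G$, the first term is at most $-G/4$. If the cause is the counter, the terms $-|\Delta_i|^2/(4G_i)$ collected since the previous doubling already sum to at most $-G/4$. Over all doublings, the terms $O(|\zeta^*|)$ sum to $O(N\log W)$.

Let $Z$ be the total increase of all scales. Summing over the executed iterations and using $TN^{-3}=O(N)$, we obtain

$$\mathbb E\Bigl[\frac1W\sum_tD^t+\frac Z4\Bigr]=O(N\log W).\tag{5}$$

A failure requires $2Z\ge W/16-2N$. By Markov's inequality and the choice of $W$, with probability at least $3/4$ there is no failure and $\sum_tD^t=O(NLW)$.

**The residuals.** Add up all changes of one variable, each divided by the scale at that time. Between two doublings this sum telescopes to $O(1)$, so the total is $O(L)$. For $y_j$, the total equals $(T/W)(q-K^T\hat\phi)_j$. Hence $\|K^T\hat\phi-q\|_\infty=O(LW/T)$.

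Fix a block and omit its index where possible. Put $\rho^t=\Delta^t/G^t$ and $\pi^t=\nu^t/W$. The telescoping argument gives $|\sum_t\chi^t\rho^t|=O(L)$. The counter rule gives $\sum_t\chi^t|\rho^t|^2=O(L)$. By the definitions,

$$\sum_t\pi^t\rho^t=\frac TW(K_i\hat y-\bar\psi_i),\qquad\sum_t(\chi^t-\pi^t)\tau^t\rho^t=\frac TW(\hat\phi_i-\bar\phi_i).\tag{6}$$

Let $\beta^t$ be a fixed component of $\pm\rho^t/22$ or of $\pm\tau^t\rho^t/22$, and let it be $0$ after a failure. It is determined before the selection, and $|\beta^t|\le1/2$. In this range $e^{\beta-\beta^2}\le1+\beta$. So the conditional expectation of $\exp(\chi^t(\beta^t-(\beta^t)^2))$ is at most $1+\pi^t\beta^t\le\exp(\pi^t\beta^t)$. It follows that

$$\mathbb E\exp\Bigl(\sum_t(\chi^t-\pi^t)\beta^t-\sum_t\chi^t(\beta^t)^2\Bigr)\le1 .$$

Over all blocks there are at most $4\kappa N$ choices of $\beta$. By Markov's inequality and a union bound, with probability at least $3/4$ all of them satisfy $\sum_t(\chi^t-\pi^t)\beta^t=O(L)$.

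Assume both good events, and put $\eta'=\sqrt\kappa LW/T\ge N^{-3}$. By (6), $|K_i\hat y-\bar\psi_i|$ and $|\hat\phi_i-\bar\phi_i|$ are $O(\eta')$. Also $\|\hat y\|_1+\sum_i|\bar\phi_i|=O(W)$. This proves claims 1 and 2.

**The covariances.** Their sum equals

$$\frac1T\sum_tD^t-\sum_i\langle\bar\psi_i-\psi_i^*,\bar\phi_i-\phi_i^*\rangle .$$

The first term is $O(NLW/T)$. Up to an error $O(\eta'W)$, the second sum equals $\langle\hat y-y^*,K^T(\bar\phi-\phi^*)\rangle$. This is also $O(\eta'W)$, because $\|K^T(\bar\phi-\phi^*)\|_\infty=O(\eta')$. The choice of $T$ gives claim 3.

**The cost.** Lines 1 and 2 are executed lazily. We maintain $K^T\phi$. Until $G_j$ changes or a block with $k_{ij}\ne0$ is selected, $y_j$ is an affine function of $t$. We store this function, together with the running sums needed for the output. A priority queue holds, for each $j$, the next iteration at which $|y_j|$ exceeds $G_j$. That iteration is found by binary search. The rates are kept in a balanced tree for sampling.

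A selection touches at most $\kappa$ coordinates. Doubling $G_j$ changes the rates of the blocks with $k_{ij}\ne0$, which makes $O(\kappa NL)$ rate changes in all. The total cost is $T(\kappa L)^{O(1)}$. ∎

### 3.2 Cut Trees

Consider a connected undirected graph on $V$ with at most $M$ edges and positive capacities $c_e$. Let $c(S)$ be the capacity of the cut around $S$.

A *cut tree* is a tree $\mathcal T$ with a map from $V$ to its nodes. A tree edge $t$ splits $V$ into two sides, and $c(t)$ denotes the capacity of this cut. The *path* of a graph edge joins the nodes of its two ends.

For $\xi\in\mathbb R^V$, let $\|\xi\|_{\mathcal T}$ be the least value of $\sum_tc(t)|\nabla\pi_t|$ over functions $\pi$ on the nodes that induce $\xi$. It is infinite if there is no such function. Equivalently, we write $\xi$ as a constant plus a combination of indicator vectors of sides, and we pay $c(t)$ per unit of the side of $t$. The triangle inequality holds. For $\xi=1_S$, thresholding shows that a finite minimum is attained by a $0/1$ function.

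The tree has *quality* $\alpha$ if $\|1_S\|_{\mathcal T}\le\alpha c(S)$ for all $S$. Integration over level sets then gives

$$\|\xi\|_{\mathcal T}\le\alpha\sum_ec_e|\nabla\xi_e|.\tag{7}$$

**Theorem 4** (Räcke, Shah and Täubig [26]; Peng [25]; see also [1])**.** *Let a connected graph have $M'\le M$ edges, with capacities within a factor $M^{O(1)}$ of each other. With $M'\log^{O(1)}M$ operations one can compute a rooted cut tree whose leaves are the vertices. It has $O(M')$ nodes and height $\log^{O(1)}M$, and with high probability in $M$ its quality is $\log^{O(1)}M$.*

Our capacities can differ by a power of $1/\epsilon$. The next lemma removes the restriction on their range, which keeps the total cost linear in $\log(1/\epsilon)$. Let $\Lambda=M^6$. A tree edge $t$ on the path of $e$ is *relevant* to $e$ if $c(t)\le\Lambda c_e$.

**Lemma 8.** *For arbitrary positive capacities, $\tilde O(M)$ operations suffice to compute, with high probability, a cut tree of quality $\tilde O(1)$ with $\tilde O(M)$ edges. Within the same bound we obtain all capacities $c(t)$, which are positive, and for each graph edge the ordered list of its relevant tree edges. Each list has length $\tilde O(1)$.*

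*Proof.* Let $\alpha\ge1$ and $h$ be the bounds on quality and height in Theorem 4. We refine a one-node tree in stages. A stage has a threshold $\theta$, initially $\min_ec_e/\Lambda^2$. An edge is *light* if $c_e<\theta/\Lambda$, *heavy* if $c_e>\theta\Lambda^2$, and *live* otherwise.

The *local graph* of a node $X$ consists of the vertices mapped to $X$ and one *port* for each tree edge at $X$. The port is obtained by contracting all vertices beyond that tree edge. We regard the vertices of a local graph as subsets of $V$.

A stage treats each node $X$ as follows. In its local graph, delete the light edges and contract the heavy ones. Apply Theorem 4 to each component, using a one-node tree for an isolated vertex, and identify the roots. Substitute the resulting tree for $X$, attaching each old tree edge at its port. Call the tree obtained from all substitutions $\mathcal T^+$.

Next, contract each new tree edge whose cut has live capacity greater than $\theta\Lambda$, and multiply $\theta$ by $\Lambda$. If all edges are now light, stop. Otherwise, if no edge is live, raise $\theta$ until one is. A tree edge that survives its own stage keeps its cut forever.

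For $S\subseteq V$ and a $0/1$ labeling of the tree edges, let $S_X$ consist of the vertices of $S$ mapped to $X$ and the ports of $X$ with label $1$. The two ports of a tree edge are complementary, so $\sum_X1_{S_X}-1_S$ is constant. We claim that the following hold at the start of each stage.

- (I1) Every tree edge has capacity at most $2\theta$. In particular, both ends of a heavy edge are at the same node.
- (I2) If $c(S)<\theta/\sqrt\Lambda$, then $\|1_S\|_{\mathcal T}\le4\alpha^2c(S)$.
- (I3) If $\theta/\sqrt\Lambda\le c(S)<\theta\sqrt\Lambda$, then some labeling has $\sum_Xc(S_X)\le3\alpha c(S)$.

They hold initially. Raising $\theta$ when no edge is live preserves them: each cut is either covered by the old (I2), or has capacity at least $\Lambda^2$ times the new threshold. The contraction rule preserves (I1). An edge is live in at most four stages, so the trees have $\tilde O(M)$ nodes.

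Suppose that $S$ cuts no heavy edge. For every labeling,

$$\|1_S\|_{\mathcal T^+}\le\alpha\sum_Xc(S_X)+\theta/\sqrt\Lambda.\tag{8}$$

To see this, consider a component $Y$ at a node $X$. Theorem 4 writes $1_{S_X\cap Y}$ as a combination of $1_Y$ and sides of new tree edges, with coefficients $0,\pm1$. Summed over the components at $X$, the tree edges used have live capacity at most $\alpha c(S_X)$. Light edges add at most $M\theta/\Lambda$ to each of them. Only light edges leave $Y$, so (I2) bounds the cost of $1_Y$ by $4\alpha^2M\theta/\Lambda$. All these additions total $\tilde O(M^2)\theta/\Lambda\le\theta/\sqrt\Lambda$, which proves (8).

For a set $S$ as in (I3), inequality (8) gives $\|1_S\|_{\mathcal T^+}\le4\alpha^2c(S)<\theta\Lambda$. An optimal $0/1$ function therefore changes only across tree edges that survive the contraction. This proves (I2) for the next stage.

Now let $\theta\sqrt\Lambda\le c(S)<\theta\Lambda^{3/2}$. With all labels $0$, we have $\sum_Xc(S_X)\le c(S)+2\sum_tc(t)\le2c(S)$. By (8), some $0/1$ function $\pi$ on $\mathcal T^+$ induces $1_S$ at cost at most $3\alpha c(S)$. Label each surviving tree edge with the value of $\pi$ at one of its ends.

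In the contracted tree, a graph edge $ab$ contributes its capacity to $\sum_Xc(S_X)$ once for each change in the sequence consisting of $1_S(a)$, the labels along its path, and $1_S(b)$. These are values of $\pi$, in order, along its path in $\mathcal T^+$. So $\sum_Xc(S_X)$ is at most the cost of $\pi$. This proves (I3) for the next stage. At termination, (I2) covers every cut.

It remains to bound the lists and the cost. The path of $e$ has one node while $e$ is heavy, and a stage multiplies its number of nodes by at most $2h+1$. A tree edge created at threshold $\theta$ is crossed by a live edge, so its capacity is at least $\theta/\Lambda$. Hence the edges relevant to $e$ are created in the at most five stages with $c_e/\Lambda^2\le\theta\le c_e\Lambda^2$. There are at most $(2h+1)^5$ of them.

The same bound holds for the path of a live edge. A stage needs to touch only these paths, because isolated vertices and ports stay at the old node, which serves as the common root. The components of the heavy edges are precomputed by Kruskal's algorithm. When one splits, its parts inherit its node. A stage thus costs $\tilde O(1)$ per live edge. At the end, we find the $c(t)$ by lowest common ancestors and subtree sums, and the lists by repeated path-minimum queries [11]. ∎

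### 3.3 Price and Flow Adjustment, Revisited

*Proof of Lemma 4.* Apply Lemma 8 to the network, ignoring directions and using the capacities $c_e$ of the current state. Let $\alpha=\tilde O(1)$ be the quality, and let $\kappa=\tilde O(1)$ bound the lengths of the lists.

**Tree coordinates.** Orient the tree edges. A vector $y$ on the tree edges defines a function $\pi$ on the nodes that vanishes at the bank and drops by $y_t/c(t)$ along $t$. Let $\xi$ be the induced vector on $V$.

For a flow $g$, let $\operatorname{load}(g)_t$ be its net amount from the tail side of $t$ to the head side, divided by $\mu c(t)$. Circulations have load zero. Put $q=\operatorname{load}(z)=-\operatorname{load}(f)$. By (C3), $\|q\|_\infty\le1$.

For an arc $e=(a,b)$, let $d_1,\dots,d_k$ be the drops of $\pi$ along the path from $a$ to $b$. Define a matrix $A_e$ and a row vector $A'_e$ by

$$A_ey=c_e(d_1,\dots,d_k)^T,\qquad A'_ey=c_e(d_1+\dots+d_k)=c_e\nabla\xi_e .$$

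In both, the column of a tree edge $t$ on the path has norm $c_e/c(t)$. For each $t$, these numbers sum to $1$ over the arcs. Moreover, $\sum_eA_e'^T\phi_e$ is the load of the flow with values $\mu c_e\phi_e$.

We next compute the load of $J(\xi)$ on $t$. Since $f+z$ has load zero, we may subtract from every term $(\xi_a+\xi_b)/2$ the mean of $\pi$ at the two ends of $t$. If $t$ is the $i$-th edge on the path of $e$, this difference is $\frac12\sum_l\operatorname{sgn}(i-l)\,d_l$. Therefore

$$\operatorname{load}(J(\xi))=\sum_eA_e^TH_eA_ey,\qquad(H_e)_{il}=\frac{f_e+(f_e+z_e)\operatorname{sgn}(i-l)}{2\mu c_e^2}.$$

The matrix $H_e$ is a nonnegative multiple of the all-ones matrix plus a skew-symmetric matrix. So it defines a monotone map, as does each of its principal submatrices. Its entries are at most $3/2$ in absolute value, because $f_e$ and $|z_e|$ are at most $\mu c_e^2$.

If $g_e=f_e$ on the fixed arcs and $g_e=f_e(1+\phi_e)$ on the free arcs, we obtain

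$$\operatorname{load}(g+J(\xi))=\sum_{e\text{ free}}A_e'^T\phi_e+\sum_eA_e^TH_eA_ey-q.\tag{9}$$

**The system.** The coordinates are the tree edges. Each arc gives a *path block* with matrix $A_e$ and set $\{(H_e\psi,\psi)\}$. Each free arc also gives a *scalar block* with matrix $A'_e$ and set

$$\{(\phi,\psi):\ \phi>-1,\ (1+\phi)(c_es_e-\psi)=2\mu'/\mu\}.$$

This set is monotone. As $c_es_e\ge1$, it contains a pair with $\psi=0$ and $|\phi|\le3$. Proposals are found by solving a linear system or a quadratic equation.

From the blocks of $e$ we remove all entries that belong to tree edges not relevant to $e$, together with the corresponding rows of $A_e$ and rows and columns of $H_e$. Then (S1) and (S2) hold. The removed entries of $A_e$ and $A'_e$ are smaller than $1/\Lambda$ in absolute value. For $y$ and $\phi$ of $\ell_1$-norm $\tilde O(M)$, this truncation changes $A'_ey$ and each coordinate of the right-hand side of (9) by $\tilde O(M^{-4})$.

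For (S3), take an exact direction $(\xi^*,g^*)$. The right-hand side of (2) is then at most $20M\mu$, and all terms on the left are nonnegative. Using (C1), (C2) and the Cauchy–Schwarz inequality, we get

$$\sum_{e\text{ free}}\frac{g^*_e}{f_e}\le20M,\qquad\sum_{e\text{ free}}c_e|\nabla\xi^*_e|\le\sum_{e\text{ free}}\frac{f_e(s_e+\sigma_e^*)}\mu\le30M,\qquad\sum_{e\text{ fixed}}c_e|\nabla\xi_e^*|\le10M .$$

By (7), $\xi^*$ comes from a vector $y^*$ with $\|y^*\|_1\le40\alpha M$. In a scalar block, take the pair $(g_e^*/f_e-1,\ c_e\nabla\xi_e^*)$. In a path block, take $(H_eA_ey^*,A_ey^*)$ with the truncated matrices. The first components of the latter pairs have total norm $O(\kappa\|y^*\|_1)$. By (9), condition (S3) holds with $N=\tilde O(M)$.

**From the solution to a direction.** Apply Theorem 3 with a sufficiently small $\eta=1/\log^{O(1)}M$. Let $\xi$ be defined by $\hat y$. For a free arc, use its scalar block to define

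$$\hat g_e=f_e(1+\hat\phi_e),\qquad\bar g_e=f_e(1+\bar\phi_e),\qquad\bar\sigma_e=s_e-\bar\psi_e/c_e .$$

For a fixed arc, let $\hat g_e=f_e$. The numbers $\bar g_e$ and $\bar\sigma_e$ are means of positive numbers. If $\operatorname{cov}_e$ is the covariance of the list, then

$$\bar g_e\bar\sigma_e=2\mu'+\mu\operatorname{cov}_e .$$

So each product is at least $2\mu'$, and their sum is at most $2M\mu'+\mu\eta N\le3M\mu'$. Also, $|\hat g_e-\bar g_e|\le\eta f_e$ and $|\sigma_e-\bar\sigma_e|\le2\eta/c_e\le2\eta s_e$.

The set of a path block is linear, so its output differs from $H_eA_e\hat y$ by $O(\kappa\eta)$. By (9), all loads of $\hat g+J(\xi)$ are $O(\kappa\eta)$ in absolute value.

It remains to make this flow a circulation. Suppose all loads of a flow are at most $\beta$ in absolute value. By the quality of the tree, its net amount across any cut $S$ is at most $\alpha\beta\mu c(S)$. By the max-flow min-cut theorem, its imbalance can be cancelled by a flow of absolute value at most $\alpha\beta\mu c_e$ on each arc.

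We compute such a flow, up to a constant factor, by repeated halving as in [28]. Apply Theorem 3 with $\eta=1/4$ and right-hand side $-\operatorname{load}/\beta$. Use one block per arc, with the truncated matrix $A'_e$. Its set consists of the pairs in which $\phi\in[-\alpha,\alpha]$ and $\psi$ lies in the normal cone of this interval at $\phi$. The flow just shown to exist, together with $y^*=0$ and $\psi^*=0$, gives (S3).

Adding $\beta\mu c_e\hat\phi_e$ to each arc changes it by at most $(\alpha+1)\beta\mu c_e$ and reduces all loads to at most $\beta/2$. We check both properties, and we retry up to $O(\log M)$ times if they fail. After $\lceil\log_2M\rceil$ halvings, we cancel the remaining imbalance along a maximum capacity spanning tree. Each edge of that tree has at least a $1/M$ fraction of the capacity of its fundamental cut, so this last step also changes an arc by at most $\alpha\beta\mu c_e$, for the initial $\beta$.

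In all, we add $O(\alpha\kappa\eta)\mu c_e$ in absolute value to $\hat g_e$. We obtain $g$ such that $g+J(\xi)$ is a circulation. Since $\mu c_e=f_e$ on the free arcs, (D1) and (D2) hold for our choice of $\eta$. The total cost is $\tilde O(M)$, and all steps succeed with probability at least $1/3$. ∎

### 3.4 Putting Everything Together

*Proof of Theorem 1.* The algorithm of Figure 1 has $R=O(\log(n/\epsilon))$ rounds. Each makes $O(\log(\mu_1/\mu_0))=O(\log m)$ adjustments, and the last makes $O(R)$ more. By Lemmas 3 to 5, each adjustment costs $\tilde O(m)$ operations in expectation. Lemma 6 gives the $\epsilon$-equilibrium. ∎

*Proof of Theorem 2.* Apply Theorem 1 with $\log(1/\epsilon)=O(n\log(nU))$, and then Lemma 7. ∎

## 4 Conclusion

For inverse polynomial accuracy, the bound of Theorem 1 is optimal up to logarithmic factors. The exponent of the logarithm is large, and we have not tried to reduce it.

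Our bounds count operations on real numbers. The inequalities that the algorithm maintains all have slack, and we expect that $O(\log(mU/\epsilon))$ bits suffice in its iterative part. We have not carried out this rounding analysis, and we claim no bound on the bit complexity.

We leave three further questions open. Can the algorithm be made deterministic? Can the factor $\log U$ be removed from Theorem 2, giving a strongly polynomial bound of $\tilde O(mn)$? Does the method extend to spending constraint utilities?

## References

1. D. Agassy, D. Dorfman, H. Kaplan. Improved tree sparsifiers in near-linear time. arXiv:2511.06574.
2. K. Arrow, G. Debreu. Existence of an equilibrium for a competitive economy. *Econometrica*, 1954.
3. Y. Carmon, Y. Jin, A. Sidford, K. Tian. Coordinate methods for matrix games. FOCS 2020.
4. A. Chambolle, C. Delplancke, M. Ehrhardt, C.-B. Schönlieb, J. Tang. Stochastic primal dual hybrid gradient algorithm with adaptive step-sizes. arXiv:2301.02511.
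5. A. Chambolle, M. Ehrhardt, P. Richtárik, C.-B. Schönlieb. Stochastic primal-dual hybrid gradient algorithm with arbitrary sampling and imaging applications. *SIAM J. Optim.*, 2018.
6. B. R. Chaudhury, K. Mehlhorn. Combinatorial algorithms for general linear Arrow-Debreu markets. arXiv:1810.01237.
7. L. Chen, R. Kyng, Y. Liu, R. Peng, M. Probst Gutenberg, S. Sachdeva. Maximum flow and minimum-cost flow in almost-linear time. *J. ACM*, 2025.
8. M. Cohen, J. Kelner, R. Kyng, J. Peebles, R. Peng, A. Rao, A. Sidford. Solving directed Laplacian systems in nearly-linear time through sparse LU factorizations. FOCS 2018.
9. M. Cohen, J. Kelner, J. Peebles, R. Peng, A. Sidford, A. Vladu. Faster algorithms for computing the stationary distribution, simulating random walks, and more. FOCS 2016.
10. N. Devanur, J. Garg, L. Végh. A rational convex program for linear Arrow-Debreu markets. arXiv:1307.8037.
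11. D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
12. R. Duan, J. Garg, K. Mehlhorn. An improved combinatorial polynomial algorithm for the linear Arrow-Debreu market. SODA 2016.
13. R. Duan, K. Mehlhorn. A combinatorial polynomial algorithm for the linear Arrow-Debreu market. arXiv:1212.0979.
14. J. Duchi, E. Hazan, Y. Singer. Adaptive subgradient methods for online learning and stochastic optimization. *J. Mach. Learn. Res.*, 2011.
15. B. C. Eaves. A finite algorithm for the linear exchange model. *J. Math. Econ.*, 1976.
16. D. Gale. The linear exchange model. *J. Math. Econ.*, 1976.
17. R. Garg, S. Kapoor. Auction algorithms for market equilibrium. *Math. Oper. Res.*, 2006.
18. J. Garg, L. Végh. A strongly polynomial algorithm for linear exchange markets. STOC 2019; arXiv:1809.06266.
19. M. Ghiyasvand, J. Orlin. A simple approximation algorithm for computing Arrow-Debreu prices. *Oper. Res.*, 2012.
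20. K. Jain. A polynomial time algorithm for computing an Arrow-Debreu market equilibrium for linear utilities. *SIAM J. Comput.*, 2007.
21. H. Jiang, Y. T. Lee, Z. Song, S. C. Wong. An improved cutting plane method for convex optimization, convex-concave games and its applications. STOC 2020; arXiv:2004.04250.
22. S. Jiang, L. Li, A. Sidford, C. Zhang. Two-sparse finite-sum optimization. arXiv:2612.06765.
23. M. Kojima, S. Mizuno, A. Yoshise. A primal-dual interior point algorithm for linear programming. In *Progress in Mathematical Programming*, 1989.
24. A. Mądry. Fast approximation algorithms for cut-based problems in undirected graphs. FOCS 2010.
25. R. Peng. Approximate undirected maximum flows in $O(m\,\mathrm{polylog}(n))$ time. SODA 2016; arXiv:1411.7631.
26. H. Räcke, C. Shah, H. Täubig. Computing cut-based hierarchical decompositions in almost linear time. SODA 2014.
27. A. Schrijver. *Theory of Linear and Integer Programming*. Wiley, 1986.
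28. J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
29. V. Shmyrev. An algorithm for finding equilibrium in the linear exchange model with fixed budgets. *J. Appl. Ind. Math.*, 2009.
30. A. Sidford, K. Tian. Coordinate methods for accelerating $\ell_\infty$ regression and faster approximate maximum flow. FOCS 2018.
31. Y. Ye. A path to the Arrow-Debreu competitive market equilibrium. *Math. Program.*, 2008.
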